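# A counterexample to Amiot's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every algebraically closed field of characteristic zero, we construct a Hom-finite algebraic 2-Calabi–Yau triangulated category with a cluster-tilting object whose endomorphism algebra is not a Jacobian algebra. This category is not equivalent to the cluster category of any quiver with potential.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic zero. Categories, functors and enhancements are $k$-linear. A Hom-finite triangulated category is *2-Calabi–Yau* (2-CY) if there is a bifunctorial isomorphism $\operatorname{Hom}(X,Y)\cong\operatorname{Hom}(Y,\Sigma^2X)^*$.

To a quiver with potential $(Q,W)$ with finite-dimensional Jacobian algebra, Amiot [Am09] attached a 2-CY category $\mathcal C_{Q,W}$. It has a cluster-tilting object whose endomorphism algebra is the Jacobian algebra. She asked about the converse.

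**Amiot's conjecture** ([Am11, Question 2.20], [KaY, Conjecture 1.1]). *Every Hom-finite, idempotent complete, algebraic 2-CY triangulated category with a cluster-tilting object is triangle equivalent to some $\mathcal C_{Q,W}$. The endomorphism algebra of the cluster-tilting object is Jacobian.*

### Previous results

The conjecture holds when the quiver of the endomorphism algebra is acyclic (Keller–Reiten [KR]), and for several other families listed in [KL, §1.3].

The strongest general results assume a right 2-CY structure on a dg enhancement, that is, a nondegenerate class in dual cyclic homology. Under this hypothesis Keller and Liu [KL] proved the conjecture for pseudo-compact enhancements. In 2026 Tomonaga [To] removed the pseudo-compactness assumption. He also gave a model by twisted Ginzburg algebras that needs no Calabi–Yau hypothesis.

Ladkani [La] found counterexamples in positive characteristic. They come from closed noncommutative 1-forms that are not exact, and such forms do not exist on path algebras in characteristic zero. To our knowledge, the conjecture as stated has remained open.

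### New results

**Theorem A.** *There is a Hom-finite, idempotent complete, algebraic 2-CY triangulated category $\mathcal C$ with a cluster-tilting object $T$ such that:*

1. *$\operatorname{End}(T)$ is basic and is not the Jacobian algebra of any quiver with potential;*
2. *no dg enhancement of $\mathcal C$ carries a right 2-CY structure;*
3. *$\mathcal C$ is not triangle equivalent to any $\mathcal C_{Q,W}$.*

*Moreover, $\mathcal C=\operatorname{per}\Gamma/\mathcal D_{fd}\Gamma$ for a complete connective dg path algebra $\Gamma$ that is topologically smooth and bimodule 3-CY.*

Thus the extra hypothesis of Keller–Liu and Tomonaga cannot be removed. It also follows that Van den Bergh's theorem [VdB], that complete Calabi–Yau algebras in degree zero come from potentials, does not extend to connective dg algebras. Davison's earlier Calabi–Yau algebras without potentials [Da] are not complete.

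Our example is large, and one integer in its construction comes from an existence argument. Its quiver has 2-cycles. We make no claim about the question restricted to quivers without loops and 2-cycles.

### Method

Our setting is related to Chen's Auslander–Iyama correspondence [Ch]: a category of Auslander type is rebuilt from its connective dg category $\mathcal P$ of projectives, inside $\operatorname{pretr}\mathcal P$. A 2-CY category with a cluster-tilting object is reduced 0-Auslander for the relative extriangulated structure [GNP]. If it is algebraic, it therefore has the form $\mathcal P*\Sigma\mathcal P$. We prescribe $\mathcal P$ by generators and relations and ask how little is needed to make $\mathcal P*\Sigma\mathcal P$ 2-CY. In the Calabi–Yau case this description is Amiot's fundamental domain, and we use it in that form.

Section 2 shows that the relations need only form an *almost closed* 1-form. This is a noncommutative, higher-order version of a notion of Behrend [Be]. Sections 3–6 construct such a form whose algebra is finite-dimensional and not Jacobian. The obstruction is in the spirit of commutative examples of Pandharipande–Thomas [PT] and Joyce [Jo]. A potential for our algebra would induce three potentials $W_1,W_2,W_3$ on a smaller quiver. For a suitable trace $\tau$ they would satisfy the incompatible conditions
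$$\tau(W_3)=\tau(W_1)+\tau(W_2),\qquad \tau(W_1)=\tau(W_3)=0,\qquad \tau(W_2)\neq0 .$$

### Conventions

Quivers are finite and paths compose from left to right. We write $\widehat{kQ}$ for the completed path algebra and $\mathfrak m$ for the arrow ideal.

A *potential* $W$ is a possibly infinite combination of cycles of positive length. Let $\mathcal J(W)$ be the closed ideal generated by its cyclic derivatives $\partial_\alpha W$, and put $\operatorname{Jac}(W)=\widehat{kQ}/\mathcal J(W)$. Every Jacobian algebra comes from a *reduced* potential, meaning one in $\mathfrak m^3$. Indeed, a linear term only deletes a vertex, and quadratic terms are removed by the splitting theorem [DWZ, Theorem 4.6]. Its proof, by completing the square, also works with loops in characteristic zero.

A *form* on $Q$ is an expression $\sigma=\sum_\alpha\sigma_\alpha\,d\alpha$. Here $\sigma_\alpha$ is a finite combination of paths of positive length from the target of the arrow $\alpha$ to its source. Let $(\sigma)\subset kQ$ be the ideal generated by the $\sigma_\alpha$, and put
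$$A(\sigma)=\widehat{kQ}/\overline{(\sigma)},\qquad \mu(\sigma)=\sum_\alpha[\alpha,\sigma_\alpha].$$
For $dW=\sum\partial_\alpha W\,d\alpha$ we have $A(dW)=\operatorname{Jac}(W)$ and $\mu(dW)=0$.

We use the *chain rule*
$$d\operatorname{tr}\pi(W)=\sum_\alpha\operatorname{tr}\big(\pi(\partial_\alpha W)\,d\pi(\alpha)\big)$$
for continuous homomorphisms $\pi$ into matrices over a completed path algebra or a power series ring. In all our applications $\pi$ sends vertex idempotents to constant matrices. The rule shows that the derivatives of $\operatorname{tr}\pi(W)$ lie in the closed ideal generated by the entries of the $\pi(\partial_\alpha W)$.

## 2. Almost closed forms give Calabi–Yau categories

We use the following theorem of Amiot [Am09, Theorem 2.1 and Proposition 2.9], in its complete version [KY, Theorem A.21].

> Let $\Gamma$ be a connective pseudo-compact dg algebra that is topologically smooth and bimodule 3-CY, with $\dim H^0\Gamma<\infty$. Then $\mathcal C_\Gamma=\operatorname{per}\Gamma/\mathcal D_{fd}\Gamma$ is Hom-finite and 2-CY, and $\Gamma$ is a cluster-tilting object with endomorphism algebra $H^0\Gamma$. The quotient functor induces an equivalence $\operatorname{add}\Gamma*\Sigma\operatorname{add}\Gamma\simeq\mathcal C_\Gamma$.

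The category $\mathcal C_\Gamma$ is algebraic because it is a dg quotient. It is idempotent complete by the last assertion.

**Theorem B.** *Let $\sigma$ be a form with $\mu(\sigma)\in(\sigma)^6$. Then $A(\sigma)=H^0\Gamma$ for a complete connective dg path algebra $\Gamma$ that is topologically smooth and bimodule 3-CY.*

*Proof.* We use homological degrees and write $\delta$ for differentials.

**The dg algebra.** Adjoin to $kQ$ a reversed arrow $\alpha^*$ of degree $1$ for each arrow $\alpha$, with $\delta\alpha^*=\sigma_\alpha$. Call the resulting dg algebra $C$, and let $\mathcal I=\ker(C\to H_0C)$.

Write $\mu(\sigma)$ as a sum of terms $p\sigma_\alpha q$ with $q\in(\sigma)^5$, and replace each $\sigma_\alpha$ so displayed by $\alpha^*$. Keeping only cycles, we obtain $h\in\mathcal I^6$ of degree $1$ with $\delta h=\mu(\sigma)$. Now adjoin a loop $t_v$ of degree $2$ at each vertex, with
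$$\delta t_v=e_v\Big(\sum_\alpha[\alpha,\alpha^*]-h\Big)e_v .$$
Then $\delta^2=0$. Let $\Gamma$ be the completion of this dg algebra, so that $H_0\Gamma=A(\sigma)$.

For a dg path algebra $E=T_lV$, with $l$ spanned by the vertices, let $\mathbf P_E$ be the standard bimodule resolution. It is the cone of $E\otimes_lV\otimes_lE\to E\otimes_lE$. The completed resolution $\mathbf P_\Gamma$ shows that $\Gamma$ is topologically smooth.

Put $X_E(M)=M\otimes_{E^e}\mathbf P_E$. The complex $X_E(E)$ is spanned by cycles and by symbols $p\,d\gamma$ of degree $|p|+|\gamma|+1$, where $\gamma$ is an arrow and $p\gamma$ is a cycle. The operator $d$ on cycles, given by the Leibniz rule and cyclic rotation, kills graded commutators and anticommutes with $\delta$. With $t=\sum t_v$, this gives
$$\delta(dt)=dh,\qquad\delta(dh)=0,\qquad dh\in X_C(\mathcal I^5)_2 .$$

**Claim.** *The map $H_2X_C(\mathcal I^5)\to H_2X_C(\mathcal I^2)$ is zero.*

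Path algebras are hereditary, so $\mathcal I$ is projective as a graded right $C$-module. Filtering by the degrees of its generators shows that it is K-flat. Hence $\mathcal I\otimes_C-$ acts on the derived category of bimodules, and $\mathcal I\otimes_C\mathcal I^j=\mathcal I^{j+1}$.

The natural map $\mathcal I\otimes_CM\to M$ is zero if $M$ is a shift of an $H_0C$-bimodule. By naturality and induction, $\mathcal I^{\otimes j}\otimes_CM\to M$ is zero in the derived category if $M$ is an iterated extension of $j$ such objects. Apply this to $M=\tau_{\le2}\mathcal I^2$, whose homology lies in degrees $0,1,2$. It follows that the composite $\mathcal I^5\to\mathcal I^2\to M$ is zero in the derived category.

The kernel of $\mathcal I^2\to M$ lies in degrees $\ge3$, so $H_2X_C(\mathcal I^2)\to H_2X_C(M)$ is injective. This proves the claim.

Thus $dh=\delta\beta$ for some $\beta\in X_C(\mathcal I^2)_3$. The 3-cycle $dt-\beta$ defines a morphism of dg bimodules
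$$\eta:\Sigma^3\operatorname{Hom}_{\Gamma^e}(\mathbf P_\Gamma,\Gamma^e)\longrightarrow\Gamma .$$

**Nondegeneracy.** Give $\alpha,\alpha^*,t_v$ the weights $3,2,5$, and let $d$ preserve weight. The terms of $\sigma_\alpha$ have weight $>2$ and those of $h$ have weight $>5$. So the associated graded of $\Gamma$ is the Ginzburg algebra of $Q$ with zero potential.

A term of $\beta$ is of one of three kinds:

- a cycle with three starred letters;
- $p\,d\alpha$, with two starred letters in $p$;
- $p\,d\alpha^*$, with $p$ of length at least two.

Each has weight $>5$. Hence, after shifting the weights of the source by $5$, the map $\eta$ is filtered and its associated graded is defined by $dt$.

That map sends the generator dual to $dt_v$ to $e_v$, up to a common sign, and sends the other generators to zero. Under the standard self-duality of the bimodule resolution of a Ginzburg algebra [Ke, Appendix], it is the augmentation of the resolution. So it is a quasi-isomorphism. The filtrations are complete and exhaustive, so $\eta$ is a quasi-isomorphism as well. ∎

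## 3. A form obtained from cyclic homology

**Proposition 1.** *There exist*

- *an integer $n\ge2$ and a surjection $\rho$ from $F=k\langle x_1,\dots,x_n\rangle$ onto a finite-dimensional commutative algebra $R$, with all $\rho(x_\nu)$ nilpotent,*
- *elements $r_1,\dots,r_p\in\ker\rho$ and $\psi\in(x_1,\dots,x_n)^3\subset F$,*
- *a form $\xi=\sum_j\xi_j\,dz_j$ on $k\langle z_1,\dots,z_p\rangle$,*

*with the following properties, where $\mathfrak s$ is the kernel of the homomorphism $k\langle z\rangle\to F$, $z_j\mapsto r_j$:*
$$\mu(\xi)\in\mathfrak s^{12},\qquad\sum_j\xi_j(r)\,dr_j=d\psi,\qquad\rho(\psi)\ne0. \tag{3.1}$$

The $\xi_j$ have no constant terms, so (3.1) implies $\rho(\partial_\nu\psi)=0$ for all $\nu$.

For a nonunital algebra $E$, put $\Omega^0E=E$ and $\Omega^qE=(k\oplus E)\otimes E^{\otimes q}$ for $q>0$. Cyclic homology is computed by the complex
$$CC_q(E)=\Omega^qE\oplus\Omega^{q-2}E\oplus\cdots$$
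with differential $b+B$. The periodicity map $S$ forgets the first summand.

Put $\Omega^1_\natural E=\Omega^1E/b\Omega^2E$. If $E$ is free, this is the space of forms with constant terms allowed. In that case $B=d$ on $\Omega^0E$ and $b=-\mu$ on $\Omega^1_\natural E$.

We use three classical theorems.

**(FT)** [FT]. Let $\mathfrak a\subset\mathcal O=k[x_1,\dots,x_n]$ be generated by a regular sequence. Then
$$HC_q(\mathcal O/\mathfrak a)=\bigoplus_iH^{2i-q}\big(\mathcal O/\mathfrak a^{i+1}\to\Omega^1_{\mathcal O}/\mathfrak a^i\Omega^1_{\mathcal O}\to\dots\to\Omega^i_{\mathcal O}/\mathfrak a\Omega^i_{\mathcal O}\big),$$
where $\Omega^\bullet_{\mathcal O}$ denotes Kähler forms and $S$ is induced by the projections. In particular, if $d\phi\in\mathfrak a^N\Omega^1_{\mathcal O}$, then the class of $\phi$ in $HC_0$ lies in the image of $S^N$.

**(CQ1)** [Qu], [CQ95]. Let $E$ be free and let $\mathfrak s\subset E$ be an ideal. Every class in the image of $S^q:HC_{2q+1}(E/\mathfrak s)\to HC_1(E/\mathfrak s)$ is represented by some $\xi\in\Omega^1_\natural E$ with $b\xi\in\mathfrak s^{q+1}$.

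**(CQ2)** Excision in periodic cyclic homology [CQ97]. For an ideal $K\subset E$, put
$$Y(E,K)=\ker\big(CC(E)\to CC(E/K)\big)\big/CC(K).$$
Then the complex $\varprojlim_SY(E,K)$ is acyclic.

*Proof of Proposition 1.* **Step 1: local algebras with $S^N\neq0$.** For $N\ge1$, put
$$n=N+3,\qquad u=x_1\cdots x_n,\qquad g_i=x_i^{N+2}-u,\qquad\mathfrak a=(g_1,\dots,g_n).$$
A common zero of the $g_i$ is either the origin or satisfies $u=x_i^{N+2}=1$. The zero set is therefore finite, and the $g_i$ form a regular sequence.

Their lowest terms $x_i^{N+2}$ also form a regular sequence. So $R_N=k[[x]]/\mathfrak a$ has associated graded algebra $k[x]/(x_1^{N+2},\dots,x_n^{N+2})$. In particular $u^{N+1}\ne0$ in $R_N$.

In new variables $t_1,\dots,t_n$, let $G=\prod_i(1+t_i)^{N+1}$, and let $G_N$ be its part of degree $\le N$. The operators
$$\mathcal D_j=N+1+\sum_i\big((N+2)\delta_{ij}-1\big)(1+t_i)\frac{\partial}{\partial t_i}$$
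kill $G$, because $n=N+3$. Each $\mathcal D_j$ is a sum of operators of degrees $0$ and $-1$. Hence $\mathcal D_jG_N$ is homogeneous of degree $N$.

Put $\phi=u^{N+1}G_N(g_1/u,\dots,g_n/u)\in\mathcal O$. Then $\phi\equiv u^{N+1}$ modulo $\mathfrak a$. From
$$x_j\partial_j(g_i/u)=\big((N+2)\delta_{ij}-1\big)(1+g_i/u)$$
we obtain
$$\partial_j\phi=\frac{u}{x_j}\,(\mathcal D_jG_N)(g_1,\dots,g_n)\in\mathfrak a^N .$$
By (FT) and naturality, $u^{N+1}\in HC_0(R_N)$ lies in the image of $S^N$. The same holds in the direct summand $HC_*(\operatorname{rad}R_N)$.

Let $E_N$ be the augmentation ideal of $k\langle x_1,\dots,x_{N+3}\rangle$. Let $K_N\subset E_N^2$ be the kernel of $E_N\to\operatorname{rad}R_N$.

**Step 2: excision is uniform.** We show that there is an $\ell$ such that, for every $N$, the map
$$S^\ell:H_{23+2\ell}Y(E_N,K_N)\to H_{23}Y(E_N,K_N)$$
is zero.

Each pair $(E_N,K_N)$ is a retract of $(E,K)=(\bigoplus_NE_N,\bigoplus_NK_N)$, so it suffices to treat this one pair. By (CQ2) and the Milnor sequence, the tower $V_i=H_{23+2i}Y(E,K)$ has $\varprojlim V_i=\varprojlim^1V_i=0$.

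The $V_i$ have countable dimension, so we can use Gray's argument [Gr]. Suppose that the images $V_i'$ of $V_i$ in $V_0$ do not stabilise. Then $\varprojlim V_0/V_i'$ has uncountable dimension, and so
$$\textstyle\varprojlim^1V_i'=\operatorname{coker}\big(V_0\to\varprojlim V_0/V_i'\big)\ne0 .$$
This is impossible, since $\varprojlim^1V_i$ surjects onto $\varprojlim^1V_i'$. The same argument applies at every stage of the tower. The stable images thus form a surjective tower with zero limit, so they vanish. This gives $\ell$.

**Step 3: the form.** Take $N=12+\ell$ and $R=R_N$. By Step 1, there is a chain $\gamma\in CC_{2N}(E_N)$ that maps to a cycle of $CC(\operatorname{rad}R)$ and whose $\Omega^0$-component maps to $u^{N+1}$.

Apply Step 2 to $(b+B)\gamma$, which has degree $23+2\ell$. We can alter $S^\ell\gamma$ by a chain mapping to zero in $CC(\operatorname{rad}R)$ to obtain $\gamma'\in CC_{24}(E_N)$ with
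$$c=(b+B)\gamma'\in CC_{23}(K_N).$$
Let $\psi$ be the $\Omega^0$-component of $\gamma'$. Then $\rho(\psi)\ne0$, and the $\Omega^1$-component $c_1$ of $c$ equals $d\psi$ in $\Omega^1_\natural E_N$.

The cycle $c$ is defined over the nonunital subalgebra $K'$ generated by finitely many elements $r_1,\dots,r_p\in K_N$. By (CQ1) with $q=11$, there is $\xi=\sum\xi_j\,dz_j$ with $\mu(\xi)\in\mathfrak s^{12}$ whose image in $\Omega^1_\natural K'$ lies in $c_1+dK'$. Deleting the constant terms of the $\xi_j$ preserves both properties. After adding an element of $K'$ to $\psi$, we obtain (3.1).

Finally, $\partial_\nu\psi\in K_N\subset E_N^2$. By Euler's identity, the parts of $\psi$ of degrees $1$ and $2$ are sums of commutators. We discard them. ∎

We fix these data for the rest of the paper.

## 4. Chains of quivers

The following construction is modelled on the triangle product with a quiver of type A, and on the quivers of $cA_n$ singularities.

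Let $Q$ be a quiver. Form $Q^{[m]}$ from $m$ copies of $Q$, and write $f^{(i)}$ for the copy of $f\in kQ$ in the $i$-th one. For $1\le i<m$, add

- an arrow $a_{i,v}:v^{(i)}\to v^{(i+1)}$ for each vertex $v$;
- an arrow $b_{i,\alpha}:v^{(i+1)}\to u^{(i)}$ for each arrow $\alpha:u\to v$.

Put $a_i=\sum_va_{i,v}$, and set $a_i=b_{i,\alpha}=0$ for $i=0,m$. Given forms $\sigma^1,\dots,\sigma^m$ on $Q$, define a form on $Q^{[m]}$ by
$$[\sigma^1,\dots,\sigma^m]=\sum_i(\sigma^i)^{(i)}+d\sum_{i,\alpha}b_{i,\alpha}\big(\alpha^{(i)}a_i-a_i\alpha^{(i+1)}\big).$$
Its ideal is generated by the elements
$$\alpha^{(i)}a_i-a_i\alpha^{(i+1)}, \tag{4.1}$$
$$(\sigma^i_\alpha)^{(i)}+a_ib_{i,\alpha}-b_{i-1,\alpha}a_{i-1}, \tag{4.2}$$
$$\sum_\alpha\big(b_{i,\alpha}\alpha^{(i)}-\alpha^{(i+1)}b_{i,\alpha}\big). \tag{4.3}$$

**Lemma 2.** *If $A(\sigma^i+\dots+\sigma^j)$ is finite-dimensional for all $i\le j$, then so is $A([\sigma^1,\dots,\sigma^m])$.*

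*Proof.* Choose $c$ such that $\mathfrak m^c=0$ in all the algebras $A(\sigma^i+\dots+\sigma^j)$. Fix $L$, and let $A$ be the quotient of $kQ^{[m]}$ by (4.1)–(4.3) and $\mathfrak m^L$. It suffices to bound the length of nonzero paths in $A$ independently of $L$.

Let $\Pi$ be the path algebra of the double of $Q$, with arrows $\alpha$ and $\alpha^*$, modulo paths of length $L$. For $0\le i\le m$, put $\sigma^{\le i}=\sigma^1+\dots+\sigma^i$, and let $J_i\subset\Pi$ be the ideal generated by the elements $\alpha^*-\sigma_\alpha^{\le i}$. By hypothesis, $J_i+J_j\supset\mathfrak m^c$ for $i\ne j$.

For $1\le i\le m$, define a nonunital homomorphism $\varphi_i:\Pi\to A$ by $f\mapsto f^{(i)}$ on $kQ$ and
$$\varphi_i(\alpha^*)=(\sigma_\alpha^{\le i})^{(i)}+a_ib_{i,\alpha}=(\sigma_\alpha^{\le i-1})^{(i)}+b_{i-1,\alpha}a_{i-1}.$$
The two expressions agree by (4.2). Using (4.1), we get
$$\varphi_i(f)a_i=a_i\varphi_{i+1}(f),\qquad\varphi_i(J_i)\subset a_iA,\qquad\varphi_i(J_{i-1})\subset Aa_{i-1}.$$
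Iterating gives
$$\varphi_i(J_m\cdots J_i)\subset a_i\cdots a_mA=0,\qquad\varphi_i(J_{i-1}\cdots J_0)\subset Aa_0\cdots a_{i-1}=0 .$$
For $j<i$, it follows that
$$\mathfrak m^{cm}\subset(J_j+J_m)\cdots(J_j+J_i)\subset J_j+\ker\varphi_i.$$
Multiplying these inclusions for $j=i-1,\dots,0$ gives $\varphi_i(\mathfrak m^{cm^2})=0$.

Every path of positive length that starts and ends in copy $i$ lies in $\varphi_i(\mathfrak m)$. Indeed, its letters $a$ and $b$ can be removed in pairs by the identities
$$a_j\varphi_{j+1}(f)b_{j,\alpha}=\varphi_j(f)a_jb_{j,\alpha}\in\varphi_j(\mathfrak m),$$
$$b_{j,\alpha}\varphi_j(f)a_j=b_{j,\alpha}a_j\varphi_{j+1}(f)\in\varphi_{j+1}(\mathfrak m).$$
A path of length $m(cm^2+1)$ visits some copy more than $cm^2$ times. It is therefore zero in $A$. ∎

## 5. Two Jacobian algebras and a trace

We now construct two finite-dimensional Jacobian algebras and a trace $\tau$ defined on both. The trace will vanish on every potential of the first algebra and on no reduced potential of the second.

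Choose $s\ge2$ with $(\operatorname{rad}R)^{s+1}=0$, and put $D=2s$. Let $\mathcal V\subset k[x_1,\dots,x_n]$ be the span of the quadratic and cubic monomials. Choose $m\ge D+2$ and $P_0,\dots,P_m\in\mathcal V$ such that:

**(i)** the Hessian of $P_i-P_j$ at the origin is invertible for $i\ne j$;

**(ii)** no nonzero polynomial function on $\mathcal V$ of degree $\le D$ vanishes at all of $P_{D+1},\dots,P_{m-1}$.

Such points can be chosen successively, each avoiding finitely many hypersurfaces. By (ii), there are scalars $\lambda_{D+1},\dots,\lambda_m$ with $\lambda_m=1$ such that
$$\sum_{j>D}\lambda_jf(P_j)=0\quad\text{for every polynomial function $f$ on $\mathcal V$ of degree}\le D. \tag{5.1}$$

Lift each $P_i$ to $F$, monomial by monomial. Apply Section 4 to the quiver with one vertex and loops $x_1,\dots,x_n$. This gives a quiver $Q'$ with vertices $1,\dots,m$, loops $x_\nu^{(i)}$ and arrows $a_i$, $b_{i,\nu}$. It also gives a potential $U$ with
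$$dU=[d(P_1-P_0),\dots,d(P_m-P_{m-1})].$$
For $\epsilon\in\{0,1\}$, put $U_\epsilon=U+\epsilon\psi^{(m)}$. This amounts to replacing $P_m$ by $P_m+\epsilon\psi$. Since $\psi$ has order at least three, (i) shows that all the algebras in the hypothesis of Lemma 2 equal $k$. Hence $\operatorname{Jac}(U_0)$ and $\operatorname{Jac}(U_1)$ are finite-dimensional.

Take commuting variables $x_1,\dots,x_n,y_1,\dots,y_n$ and put $\eta_{i,\nu}=y_\nu-\partial_\nu P_i$. With $E_{ij}$ the matrix units, define $\theta:\widehat{kQ'}\to M_m(k[[x,y]])$ by
$$e_i\mapsto E_{ii},\qquad x_\nu^{(i)}\mapsto x_\nu E_{ii},\qquad a_i\mapsto E_{i,i+1},\qquad b_{i,\nu}\mapsto\eta_{i,\nu}E_{i+1,i}.$$
This homomorphism is continuous, because a path has fewer than $m$ consecutive letters $a$.

Let $\iota_P$ be the substitution $y_\nu=\partial_\nu P$. Put $\iota_j=\iota_{P_j}$ for $j<m$, and $\iota_m=\iota_{P_m+\epsilon\psi}$. For $j<m$ we have $\iota_j\eta_{j,\nu}=0$, so $\iota_j\theta$ is block triangular. Thus, for every $j\le m$, the upper left $j\times j$ block of $\iota_j\theta$ is a homomorphism $\theta_j$. Define a continuous trace
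$$\tau:\widehat{kQ'}\to R,\qquad\tau(f)=\sum_{j>D}\lambda_j\,\rho\big(\operatorname{tr}\theta_j(f)\big).$$
It does not depend on $\epsilon$, because $\rho(\partial_\nu\psi)=0$.

For $\Phi\in k[[x,y]]$, the map $P\mapsto\rho(\iota_P\Phi)$ is polynomial of degree $\le s$. So (5.1) gives
$$\sum_{j>D}\lambda_j\,\rho(\iota_j\Phi)=0. \tag{5.2}$$

**Proposition 3.**

(a) *The trace $\tau$ vanishes on $\mathcal J(U_0)$, on $\mathcal J(U_1)$, and on the closed ideal generated by $r_1^{(m)},\dots,r_p^{(m)}$.*

(b) *If $W$ is a potential on $Q'$ with $\mathcal J(W)\subset\mathcal J(U_0)$, then $\tau(W)=0$.*

(c) *Let $W'$ be a reduced potential on any quiver, with an isomorphism $\operatorname{Jac}(W')\cong\operatorname{Jac}(U_1)$. Then $\tau$ is nonzero on the image of $W'$.*

*Proof.* **(a)** Substitution in (4.1)–(4.3) shows:

$(*)$ *$\theta_j$ kills $\partial_\alpha U_\epsilon$ unless $\alpha$ is a loop at vertex $1$.*

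If $\alpha$ is such a loop and $f=g(\partial_\alpha U_\epsilon)g'$, then $\operatorname{tr}\theta_j(f)=\iota_j\Phi$. Here $\Phi=\theta\big((\partial_\alpha U_\epsilon)g'g\big)_{11}$ is independent of $j$. So $\tau(f)=0$ by (5.2). The last assertion holds because each $\rho\theta_j$ kills $r_1^{(m)},\dots,r_p^{(m)}$.

**(b)** We treat both values of $\epsilon$. Let $W$ be a potential with $\mathcal J(W)\subset\mathcal J(U_\epsilon)$, and put $w_j=\operatorname{tr}\theta_j(W)\in k[[x]]$. This series has no constant term. Consider the commutative 1-form
$$\beta=\sum_\alpha\operatorname{tr}\big(\theta(\partial_\alpha W)\,d\theta(\alpha)\big),$$
where $\alpha$ runs over the arrows $x^{(i)}_\nu$ and $b_{i,\nu}$ with $i\le D$. Give $x,y,dx,dy$ weight one, and write $\beta=\sum_q\beta_q$ by weight. We claim that
$$dw_j\equiv\iota_j\beta\quad\text{modulo weight}>D,\qquad\text{for }D<j\le m. \tag{5.3}$$

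Expand $dw_j$ by the chain rule. The arrows $a_i$ contribute zero, and the arrows used in $\beta$ contribute $\iota_j\beta$. For every other arrow $\alpha$, the element $\partial_\alpha W\in\mathcal J(U_\epsilon)$ starts at a vertex $>D$. By $(*)$, its image under $\theta_j$ is a sum of images of paths that descend from there to vertex $1$. Such a path contains at least $D$ letters $b$, so its contribution has weight $>D$. This proves (5.3).

Hence $\iota_{P_j}d\beta\equiv0$ modulo weight $>D$, for $D<j<m$. The part of $\iota_Pd\beta$ of weight $\le D$ is polynomial in $P$ of degree $\le D$. By (ii), it vanishes for all $P\in\mathcal V$.

Write $P=P'+tP''$, with $P'$ quadratic and $P''$ cubic. The coefficient of $t^e$ in $\iota_Pd\beta_q$ has weight $q+e$, and it is zero for $e>q$. Since $D=2s$, we conclude that
$$\iota_Pd\beta_q=0\qquad\text{for all }P\in\mathcal V\text{ and all }q\le s.$$

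At a point $x\ne0$, the gradient and Hessian of $P\in\mathcal V$ can be prescribed arbitrarily. To see this, take $x=(1,0,\dots,0)$ and use the monomials $x_1^2$, $x_1^3$, $x_1x_\nu$, $x_1^2x_\nu$ and $x_\nu x_{\nu'}$ with $\nu,\nu'>1$. So at every point $(x,y)$ with $x\neq0$, the 2-form $d\beta_q$ vanishes on the graph of every symmetric matrix $H$.

In terms of its $dx\,dx$, $dy\,dx$ and $dy\,dy$ blocks $M_0,M_1,M_2$, this says
$$M_0+HM_1-M_1^{\mathsf T}H+HM_2H=0\qquad\text{for all symmetric }H.$$
Scaling $H$ shows that $M_0=M_2=0$, and that $M_1$ is symmetric and commutes with all symmetric matrices. So $M_1$ is scalar. Therefore $d\beta_q=f_q\omega$, where $\omega=\sum dy_\nu\wedge dx_\nu$ and $f_q$ is a polynomial.

Since $df_q\wedge\omega=0$ and $n\ge2$, the polynomial $f_q$ is constant. By weight, it is zero unless $q=2$. Put $c=f_2$. The Poincaré lemma gives
$$\beta\equiv c\sum_\nu y_\nu dx_\nu+d\Phi\quad\text{modulo weight}>s,\qquad\Phi(0)=0 .$$
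By (5.3), we have $w_j\equiv cP_j+\iota_j\Phi$ modulo $(x)^{s+1}$, with the extra term $c\epsilon\psi$ when $j=m$. Now (5.1) and (5.2) give
$$\tau(W)=c\,\epsilon\,\rho(\psi),\qquad\text{where }d\beta_2=c\,\omega. \tag{5.4}$$
For $\epsilon=0$, this proves (b).

**(c)** Let $Q^\circ$ be $Q'$ without its loops, and let $H_i$ be the Hessian of $P_i-P_{i-1}$ at the origin. In $\operatorname{Jac}(U_1)$, the relations (4.2) can be solved for the loops. In vector notation,
$$x^{(i)}=H_i^{-1}(b_{i-1}a_{i-1}-a_ib_i)+\text{longer paths in }Q^\circ. \tag{5.5}$$
Substituting into (4.1) and (4.3) gives $\operatorname{Jac}(U_1)=\widehat{kQ^\circ}/I^\circ$ with $I^\circ\subset\mathfrak m^3$.

Compose the given isomorphism with an inner automorphism so that it matches the vertex idempotents. This does not change the value of $\tau$. Both presentations are minimal, so the isomorphism lifts to an isomorphism of completed path algebras. It carries $W'$ to a reduced potential $W$ on $Q^\circ$, whose Jacobian ideal is $I^\circ$ by the chain rule. Cycles in $Q^\circ$ have even length, so $W\in\mathfrak m^4$. Viewed on $Q'$, the potential $W$ satisfies (5.4) with $\epsilon=1$. It remains to show that $c\ne0$.

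Let $C_{\nu\nu'}$ be the coefficient in $W$ of the cyclic word $a_Da_{D+1}b_{D+1,\nu}b_{D,\nu'}$. Substituting (5.5) into (4.1) with $i=D$ gives an element of $I^\circ$ whose cubic part involves a path $a_Da_{D+1}b_{D+1,\nu}$. This cubic part is a linear combination of cyclic derivatives of the quartic part of $W$. Hence the matrix $(C_{\nu\nu'})$ is nonzero.

Write $\operatorname{tr}\theta(W)=f(\eta)$, where the power series $f$ is obtained from $W$ by setting $a_i=1$ and treating $b_{i,\nu}=\eta_{i,\nu}$ as independent commuting variables. Then
$$\beta=\sum_{i\le D}\sum_\nu\frac{\partial f}{\partial\eta_{i,\nu}}\,d\eta_{i,\nu}.$$
The quadratic part of $f$ couples only equal or adjacent indices $i$. Monomials involving only indices $\le D$ contribute exact forms to $\beta$. With bars denoting linear parts, we get
$$d\beta_2=\sum_{\nu,\nu'}C_{\nu\nu'}\,d\bar\eta_{D+1,\nu}\wedge d\bar\eta_{D,\nu'} .$$
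By (i), the $2n$ linear forms $\bar\eta_{D,\nu}$ and $\bar\eta_{D+1,\nu}$ are independent. So $d\beta_2\ne0$, and hence $c\neq0$. ∎

## 6. The counterexample

Let $\widetilde Q$ be $Q'$ with additional loops $z_1,\dots,z_p,z_1',\dots,z_p'$ at the vertex $m$. From now on, $r_j$ and $\psi$ denote their copies at this vertex. Define three forms on $\widetilde Q$:
$$\begin{aligned}
\sigma^1&=d\Big(U+\sum_jz_j'z_j\Big)-\xi,\\
\sigma^2&=d\Big(U+\psi+\sum_jz_j'(z_j-2r_j)\Big),\\
\sigma^3&=\sigma^1+\sigma^2=d\Big(2U+\psi+2\sum_jz_j'(z_j-r_j)\Big)-\xi .
\end{aligned}$$
Put
$$Q=\widetilde Q^{[2]},\qquad\sigma=[\sigma^1,\sigma^2],\qquad A=A(\sigma).$$
Superscripts $(1)$ and $(2)$ now refer to the two copies of $\widetilde Q$. We write $\mathbf a$ and $\mathbf b_\alpha$ for the elements $a_1$ and $b_{1,\alpha}$ connecting them.

**Lemma 4.** *The algebra $A$ is finite-dimensional.*

*Proof.* Define continuous retractions $\chi_1,\chi_2,\chi_3:\widehat{k\widetilde Q}\to\widehat{kQ'}$ by sending $(z_j,z_j')$ to
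$$(0,0),\qquad(2r_j,0),\qquad\big(r_j,\tfrac12\xi_j(r)\big),$$
respectively. The coefficients of $dz_j'$ and $dz_j$ in $\sigma^i$ impose exactly the substitution $\chi_i$.

After this substitution, the remaining coefficients are those of $dU$ for $i=1$, and of $d(U+\psi)$ for $i=2$. For $i=3$ they are those of
$$2\,dU+d\psi-\sum_j\xi_j(r)\,dr_j=2\,dU,$$
by (3.1). So the $\chi_i$ induce isomorphisms
$$A(\sigma^1)\cong\operatorname{Jac}(U_0),\qquad A(\sigma^2)\cong\operatorname{Jac}(U_1),\qquad A(\sigma^3)\cong\operatorname{Jac}(U_0). \tag{6.1}$$
Now apply Lemma 2. ∎

**Lemma 5.** *We have $\mu(\sigma)\in(\sigma)^6$.*

*Proof.* Work in the uncompleted algebra $\Lambda=kQ/(\sigma)$. By (4.1) and (4.2),
$$f^{(1)}\mathbf a=\mathbf af^{(2)},\qquad(\sigma^1_\alpha)^{(1)}=-\mathbf a\mathbf b_\alpha,\qquad(\sigma^2_\alpha)^{(2)}=\mathbf b_\alpha\mathbf a .$$
Therefore $g^{(1)}\in\mathbf a\Lambda$ for every $g\in(\sigma^1)$. Also
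$$(\sigma_\alpha^3)^{(1)}\mathbf a=-\mathbf a\mathbf b_\alpha\mathbf a+\mathbf a\mathbf b_\alpha\mathbf a=0,$$
so $f^{(1)}\mathbf a=0$ for every $f\in(\sigma^3)$. Hence $(fg)^{(1)}=0$ for all such $f$ and $g$.

The ideal $(\sigma^1)$ contains every $z_j$, and $(\sigma^3)$ contains every $z_j-r_j$. So both contain $\mathfrak s$, and $(\mathfrak s^2)^{(1)}\subset(\sigma)$. Since $\sigma+\xi^{(1)}$ is exact, (3.1) gives
$$\mu(\sigma)=-\mu(\xi)^{(1)}\in(\mathfrak s^{12})^{(1)}\subset(\sigma)^6. \qquad∎$$

**Proposition 6.** *The algebra $A$ is not a Jacobian algebra.*

*Proof.* Suppose that $A\cong\operatorname{Jac}(W^\sharp)$ for a reduced potential $W^\sharp$ on a quiver $Q^\sharp$. After an inner automorphism, the isomorphism matches the vertex idempotents. Lift it to a continuous homomorphism $\widehat{kQ^\sharp}\to\widehat{kQ}$, and let $W$ be the image of $W^\sharp$. By the chain rule, $\mathcal J(W)\subset\overline{(\sigma)}$.

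For $i=1,2$, let $\pi_i:\widehat{kQ}\to\widehat{kQ'}$ apply $\chi_i$ to copy $i$, and kill the other copy and the connecting arrows. Define a continuous homomorphism $\pi_3:\widehat{kQ}\to M_2(\widehat{kQ'})$ by
$$f^{(i)}\mapsto\chi_3(f)E_{ii},\qquad\mathbf a\mapsto E_{12},\qquad\mathbf b_\alpha\mapsto-\chi_3(\sigma^1_\alpha)E_{21}.$$
Put
$$W_1=\pi_1(W),\qquad W_2=\pi_2(W),\qquad W_3=\operatorname{tr}\pi_3(W).$$

**First, $\tau(W_1)=\tau(W_3)=0$.** By (6.1), $\pi_1$ maps $\overline{(\sigma)}$ into $\mathcal J(U_0)$.

The map $\pi_3$ kills (4.1), and it kills (4.2) for $i=1$. It sends (4.2) for $i=2$ to $\chi_3(\sigma^3_\alpha)E_{22}$. It sends (4.3) to $\chi_3(\mu(\sigma^1))E_{21}$, which equals $\chi_3(\mu(\sigma^3))E_{21}$ because $\sigma^2$ is exact. So $\pi_3$ maps $\overline{(\sigma)}$ into $M_2(\mathcal J(U_0))$, again by (6.1).

By the chain rule, $\mathcal J(W_1)$ and $\mathcal J(W_3)$ lie in $\mathcal J(U_0)$. Now Proposition 3(b) applies.

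**Second, $\tau(W_2)\ne0$.** Let $e$ be the sum of the vertex idempotents of copy $1$. The map $\pi_2$ identifies $A/AeA$ with $\operatorname{Jac}(U_1)$. But $A/AeA$ is also the Jacobian algebra of the restriction of $W^\sharp$ to the remaining vertices. This restricted potential is reduced, and its image in $\operatorname{Jac}(U_1)$ is the class of $W_2$. So Proposition 3(c) applies.

**Third, $\tau(W_3)=\tau(W_1)+\tau(W_2)$.** Let $\mathcal K\subset\widehat{kQ'}$ be the closed ideal generated by $\mathcal J(U_0)$ and the $r_j$. Modulo $\mathcal K$, the three maps $\chi_i$ coincide. In particular,
$$\chi_3(\sigma^1_\alpha)\equiv\chi_1(\sigma^1_\alpha)\equiv0\pmod{\mathcal K}.$$
So modulo $\mathcal K$, the homomorphism $\pi_3$ is upper triangular with diagonal entries $\pi_1$ and $\pi_2$. Hence $W_3-W_1-W_2\in\mathcal K$. By Proposition 3(a), $\tau$ vanishes on $\mathcal K$.

These three statements are contradictory. ∎

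**Proof of Theorem A.** By Lemma 5 and Theorem B, we have $A=H^0\Gamma$ for a complete connective dg path algebra $\Gamma$ that is topologically smooth and bimodule 3-CY. By Lemma 4 and Amiot's theorem, $\mathcal C=\mathcal C_\Gamma$ is Hom-finite, idempotent complete, algebraic and 2-CY. The object $T=\Gamma$ is cluster-tilting, with basic endomorphism algebra $A$. Proposition 6 proves (1).

For (2), we use [To, Theorem D]. Consider a pretriangulated dg category whose homotopy category is Hom-finite and idempotent complete, with a right 2-CY structure and a basic cluster-tilting object $M$. That theorem says it is quasi-equivalent to the dg cluster category of a quiver with potential, with $M$ corresponding to the free module. In particular $\operatorname{End}(M)$ is Jacobian. So (1) implies (2).

Finally, the canonical dg enhancement of any $\mathcal C_{Q,W}$ carries a right 2-CY structure [KL, Theorem B, proof of (i)⇒(ii)]. So (2) implies (3). ∎

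## References

[Am09] C. Amiot, *Cluster categories for algebras of global dimension 2 and quivers with potential*, Ann. Inst. Fourier 59 (2009).

[Am11] C. Amiot, *On generalized cluster categories*, arXiv:1101.3675.

[Be] K. Behrend, *Donaldson–Thomas type invariants via microlocal geometry*, Ann. of Math. 170 (2009).

[Ch] X. Chen, *Auslander–Iyama correspondence for exact dg categories*, arXiv preprint, 2023.

[CQ95] J. Cuntz, D. Quillen, *Cyclic homology and nonsingularity*, J. Amer. Math. Soc. 8 (1995).

[CQ97] J. Cuntz, D. Quillen, *Excision in bivariant periodic cyclic cohomology*, Invent. Math. 127 (1997).

[Da] B. Davison, *Superpotential algebras and manifolds*, Adv. Math. 231 (2012).

[DWZ] H. Derksen, J. Weyman, A. Zelevinsky, *Quivers with potentials and their representations I*, Selecta Math. 14 (2008).

[FT] B. Feigin, B. Tsygan, *Additive K-theory and crystalline cohomology*, Funct. Anal. Appl. 19 (1985).

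[GNP] M. Gorsky, H. Nakaoka, Y. Palu, *Hereditary extriangulated categories: silting objects, mutation, negative extensions*, arXiv preprint, 2023.

[Gr] B. Gray, *Spaces of the same n-type, for all n*, Topology 5 (1966).

[Jo] D. Joyce, *A classical model for derived critical loci*, J. Differential Geom. 101 (2015).

[KaY] M. Kalck, D. Yang, *Relative singularity categories III: Cluster resolutions*, arXiv:2006.09733.

[Ke] B. Keller, *Deformed Calabi–Yau completions*, with an appendix by M. Van den Bergh, J. Reine Angew. Math. 654 (2011).

[KL] B. Keller, J. Liu, *On Amiot's conjecture*, arXiv:2311.06538.

[KR] B. Keller, I. Reiten, *Acyclic Calabi–Yau categories*, Compos. Math. 144 (2008).

[KY] B. Keller, D. Yang, *Derived equivalences from mutations of quivers with potential*, Adv. Math. 226 (2011).

[La] S. Ladkani, *2-CY-tilted algebras that are not Jacobian*, arXiv:1403.6814.

[PT] R. Pandharipande, R. P. Thomas, *Almost closed 1-forms*, Glasgow Math. J. 56 (2014).

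[Qu] D. Quillen, *Cyclic homology and algebra extensions*, K-Theory 3 (1989).

[To] R. Tomonaga, *Auslander correspondence for higher stable dg categories and cluster Morita theory*, arXiv:2608.30740.

[VdB] M. Van den Bergh, *Calabi–Yau algebras and superpotentials*, Selecta Math. 21 (2015).
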